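# A Complete Invariant for Generic Ergodic Actions of Kazhdan Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foreman and Weiss proved that conjugacy of free ergodic actions of an infinite amenable group is turbulent, so that no comeager set of such actions can be classified by countable structures. We prove that the opposite holds for every infinite group with Kazhdan's property (T). On a dense $G_\delta$ set of ergodic actions of such a group, we construct a countable structure that is a complete invariant for conjugacy and depends on the action in a Borel way. In particular, conjugacy of ergodic actions of a Kazhdan group is never generically turbulent. The same results hold for weakly mixing actions of a Kazhdan group and for tempered actions of any nonamenable group. The invariant is built from the approximate codewords of an expander code.

We also show that the generic action in each of these classes has a totally disconnected centralizer. Finally, we construct a Kazhdan group for which every conjugacy class of ergodic actions is meager. Its generic ergodic actions are classified by countable structures, but not by real numbers.

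## 1 Introduction

An irrational rotation of the circle can be recognized from its eigenvalues, and a coin-tossing process from its entropy. The isomorphism problem of ergodic theory asks for invariants of this kind that apply to all ergodic systems, or at least to a typical one. For a single transformation no countable invariant will do. The obstruction, called *turbulence*, persists when any meager set of systems is discarded.

This paper shows that the obstruction disappears when the acting group is sufficiently rigid. For a group with property (T), the measurable sets of a typical ergodic action can be stored in an error-correcting code that lives on the orbits. The approximate codewords fall into countably many well separated clusters, and these clusters determine the action.

### 1.1 Motivation and Historical Background

Let $\Gamma$ be a countably infinite group and let $(X,\mu)$ be a standard nonatomic probability space. The measure preserving actions of $\Gamma$ on $(X,\mu)$ form a Polish space $A(\Gamma)$, on which $\operatorname{Aut}(X,\mu)$ acts by conjugation. The ergodic actions form an invariant Polish subspace $\mathrm{ERG}(\Gamma)$. A set of actions is *classifiable by countable structures* if one can assign a countable structure to each of its members, in a Borel way, so that two actions are conjugate exactly when their structures are isomorphic. The classifications of Halmos and von Neumann [HvN42] and of Ornstein [Orn70] are of this form.

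Hjorth proved that no such classification exists for all ergodic transformations [Hjo01]. Foreman and Weiss then proved that conjugation on the free ergodic actions of an infinite amenable group is turbulent [FW04]. This rules out a classification on any comeager subset of $\mathrm{ERG}(\Gamma)$.

The first of these theorems has been extended to all infinite groups. The free weakly mixing actions of $\Gamma$ are never classifiable by countable structures [Kec10, Thm. 13.7], [KLP10]. Tucker-Drob showed that the same is true inside each weak equivalence class of free actions [TD15]. These proofs transfer turbulence from spaces of unitary representations to special families of actions. They do not describe the generic ergodic action.

The question of generic turbulence on $\mathrm{ERG}(\Gamma)$ for arbitrary $\Gamma$ is taken up by Kechris [Kec10, §13]; see also the discussion following [TD15, Question 6.7]. If $\Gamma$ does not have property (T), then $\mathrm{ERG}(\Gamma)$ is comeager in $A(\Gamma)$ [KP08]. The latter space contains a turbulent point with dense orbit [KLP10], so generic turbulence holds unless one conjugacy class is comeager. If $\Gamma$ has property (T), then $\mathrm{ERG}(\Gamma)$ is closed and nowhere dense in $A(\Gamma)$ [Kec10, §12], and this argument gives no information. We have not found the question decided in the literature for any infinite Kazhdan group. We answer it for all of them.

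The closest rigidity result known to us is due to Hjorth. For a Kazhdan group, conjugacy classes of ergodic actions are relatively open in the *uniform* topology [Hjo05], [Kec10, §14]. That topology is not separable, and the result applies equally to the unclassifiable families above.

Our tools come from coding theory. We use a Tanner code [Tan81] with a Reed–Solomon local code, and our distance estimate is a measurable version of the one of Sipser and Spielman [SS96]. Information is stored in the constant term of a polynomial, as in Shamir's secret sharing scheme [Sha79]. Austin, Bowen, and Shriver have used the clustering of approximate codewords in ergodic theory, to study sofic entropy and the weak Pinsker property [ABS23]. We prove genericity by showing that every action has an extension with the desired property. Bowen used this strategy to prove that zero entropy is generic [Bow16], building on work of Seward [Sew14].

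Two related questions are not addressed here. We do not decide whether $\mathrm{SL}_3(\mathbb Z)$ has a comeager conjugacy class of ergodic actions. We also do not treat the two spaces in [TD15, Question 6.7], which are different from the classes considered below.

### 1.2 Outline and Main Results

Section 2 reviews the space of actions and Hjorth's theory of turbulence. It also isolates the two properties of a class of actions that our proofs use.

In Section 3 we define the code and prove two facts about it. Two approximate codewords are either very close or far apart, and every measurable set is stored by an exact codeword in a suitable extension.

Section 4 contains the construction of the invariant. The following statement collects Proposition 2.5, Theorems 4.2 and 4.5, and Corollaries 4.6 and 4.9.

**Theorem.** *Let $\mathcal A$ be one of the following Polish spaces:*

- *the ergodic actions of an infinite countable group with property (T),*
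- *the weakly mixing actions of an infinite countable group with property (T),*
- *the tempered actions of a countable nonamenable group.*

*There is a conjugation invariant dense $G_\delta$ set $\mathcal C\subset\mathcal A$ that is classifiable by countable structures. In particular, conjugation on $\mathcal A$ is not generically turbulent. Every action in $\mathcal A$ is a factor of an action in $\mathcal C$. The centralizer of every action in $\mathcal C$ has a neighborhood basis at the identity consisting of open subgroups.*

The last assertion implies that the generic action commutes with no nontrivial flow. By contrast, the generic transformation embeds in a flow [RS03].

Together with the known results for groups without property (T), the theorem gives the following.

**Corollary (4.7).** *Let $\Gamma$ be a countably infinite group. Conjugation on $\mathrm{ERG}(\Gamma)$ is generically turbulent if and only if $\Gamma$ does not have property (T) and no conjugacy class is comeager in $\mathrm{ERG}(\Gamma)$.*

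A comeager conjugacy class would make generic classification trivial. In Section 5 we show that this is not the explanation for our theorem.

**Theorem (5.4).** *There is an infinite group $\Gamma$ with property (T) such that every conjugacy class is meager in $\mathrm{ERG}(\Gamma)$. No invariant comeager subset of $\mathrm{ERG}(\Gamma)$ has a Borel complete invariant with values in $\mathbb R$.*

## 2 Mathematical Background

Throughout, $\Gamma$ is a countably infinite group with identity $e$ and left regular representation $\lambda$. Actions are measure preserving, probability spaces are standard, and null sets are ignored.

### 2.1 The Space of Actions

We refer to [Kec10] for this material. The measure algebra $\mathrm{MALG}$ of $(X,\mu)$ is a complete separable metric space with distance $\mu(A\triangle B)$. The group $\operatorname{Aut}(X,\mu)$ carries the topology of pointwise convergence on $\mathrm{MALG}$. For $a\in A(\Gamma)$ and $\gamma\in\Gamma$, let $\gamma^a$ be the corresponding transformation. A basic neighborhood of $a$ has the form

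$$
\{b\in A(\Gamma):\mu(\gamma^bA_j\triangle\gamma^aA_j)<\varepsilon\text{ for all }\gamma\in Q\text{ and }j\le k\},\tag{2.1}
$$

where $Q\subset\Gamma$ is finite and contains $e$. We write $T\cdot a=TaT^{-1}$.

Let $\kappa^a$ be the Koopman representation of $a$ on the space $L^2_0(X)$ of functions with mean zero. The action $a$ is:

- *ergodic* if $\kappa^a$ has no nonzero invariant vector,
- *weakly mixing* if $\kappa^a$ has no nonzero finite-dimensional subrepresentation,
- *tempered* if $\|\kappa^a(z)\|\le\|\lambda(z)\|$ for all $z$ in the group ring $\mathbb C\Gamma$.

The first two classes are $G_\delta$ in $A(\Gamma)$ [Kec10, §12]. The third is closed, since $a\mapsto\|\kappa^a(z)\|$ is lower semicontinuous. All three contain the Bernoulli shifts.

An action $b$ on $(Z,\nu)$ is an *extension* of $a$ if there is an equivariant measure preserving map $\pi:Z\to X$. The following lemma is standard; compare [Kec10, Prop. 10.1].

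**Lemma 2.1.** *Let $\pi:Z\to X$ exhibit $b$ as an extension of $a$. Given $A\in\mathrm{MALG}$ and a neighborhood $U$ of $a$, there is an isomorphism of probability spaces $T:Z\to X$ such that $TbT^{-1}\in U$ and $T(\pi^{-1}A)=A$.*

*Proof.* We may assume that $U$ has the form (2.1). Let $\mathcal P$ be the finite partition generated by $A$ and the sets $\gamma^aA_j$, for $\gamma\in Q$ and $j\le k$. Both spaces are nonatomic, so there is an isomorphism $T$ with $T(\pi^{-1}P)=P$ for all $P\in\mathcal P$. Then $T\gamma^bT^{-1}A_j=T\pi^{-1}(\gamma^aA_j)=\gamma^aA_j$. ∎

### 2.2 Turbulence and Countable Structures

Let a Polish group $H$ act continuously on a Polish space $Y$. Let $U$ be an open neighborhood of $y\in Y$ and let $V$ be an open neighborhood of the identity in $H$. The *local orbit* $\mathcal O(y,U,V)$ is the set of points that can be reached from $y$ by finitely many steps from $V$ without leaving $U$. The point $y$ is *turbulent* if all of its local orbits are somewhere dense.

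The action is *turbulent* if every orbit is dense and meager and every point is turbulent. It is *generically turbulent* if its restriction to some invariant dense $G_\delta$ set is turbulent.

For a countable relational language $\mathcal L$, let $\operatorname{Mod}(\mathcal L)$ be the Polish space of $\mathcal L$-structures with universe $\mathbb N$.

**Theorem 2.2** ([Hjo00, Thms. 3.18 and 3.21]).

(a) *The action of $H$ on $Y$ is generically turbulent if and only if every orbit is meager and some point with dense orbit is turbulent.*

(b) *In this case, every Baire measurable map $Y\to\operatorname{Mod}(\mathcal L)$ that sends each orbit into an isomorphism class sends a comeager set into a single isomorphism class.*

### 2.3 Classes with a Uniform Spectral Gap

**Definition 2.3.** An extension $\pi:Z\to X$ is *regular* if the Koopman representation on $L^2(Z)\ominus L^2(X)$ is contained in a multiple of $\lambda$.

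Sections 3 and 4 use only the following properties of a class of actions.

**Assumption 2.4.** The set $\mathcal A\subset A(\Gamma)$ is nonempty, conjugation invariant, and $G_\delta$. Moreover:

**(A1)** There are a nonempty finite symmetric set $S\subset\Gamma$ and a number $r<1$ such that

$$
\Big\|\frac1{|S|}\sum_{s\in S}\varrho(s)\Big\|\le r
$$

whenever $\varrho=\lambda$ or $\varrho=\kappa^a$ with $a\in\mathcal A$.

**(A2)** If $b\in A(\Gamma)$ is a regular extension of a member of $\mathcal A$, then $b\in\mathcal A$.

**Proposition 2.5.** *If $\Gamma$ has property (T), then Assumption 2.4 holds for the ergodic actions and for the weakly mixing actions. If $\Gamma$ is nonamenable, then it holds for the tempered actions.*

*Proof.* Suppose that $Q\subset\Gamma$ is finite and that every unit vector of a unitary representation $\varrho$ is moved by at least $\varepsilon>0$ by some element of $Q$. Put $S=Q\cup Q^{-1}\cup\{e\}$. The operator $P=|S|^{-1}\sum_{s\in S}\varrho(s)$ is self-adjoint, and every unit vector $\xi$ satisfies

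$$
-1+\frac2{|S|}\le\langle P\xi,\xi\rangle=1-\frac1{2|S|}\sum_{s\in S}\|\varrho(s)\xi-\xi\|^2\le1-\frac{\varepsilon^2}{2|S|}.\tag{2.2}
$$

If $\Gamma$ has property (T), one pair $(Q,\varepsilon)$ works for all representations without nonzero invariant vectors. These include $\lambda$, since $\Gamma$ is infinite. If $\Gamma$ is nonamenable, some pair works for $\lambda$, and the resulting norm bound passes to $\kappa^a$ for every tempered $a$. This proves (A1).

If $b$ is a regular extension of $a$, then $\kappa^b$ is the direct sum of $\kappa^a$ and a subrepresentation of a multiple of $\lambda$. The second summand has no nonzero finite-dimensional subrepresentation, and its norms are dominated by those of $\lambda$. This proves (A2) in all three cases. ∎

## 3 Expander Codes over a Measure Preserving Action

In this section and the next, $\mathcal A$ satisfies Assumption 2.4. Section 3.1 defines the code and proves that approximate codewords cluster. Section 3.2 solves the equations of the code on the group itself. Section 3.3 uses these solutions to build extensions.

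### 3.1 The Code and Its Gap

Choose $l$ with $r^l\le1/8$, and put $I=S^l$ and $d=|I|$. For $i=(g_1,\dots,g_l)\in I$, define

$$
s_i=g_1\cdots g_l\qquad\text{and}\qquad\bar\imath=(g_l^{-1},\dots,g_1^{-1}).
$$

Then $i\mapsto\bar\imath$ is an involution of $I$ and $s_{\bar\imath}=s_i^{-1}$. The elements $s_i$ need not be distinct, and some may equal $e$.

For the representations in (A1), the operator $d^{-1}\sum_i\varrho(s_i)$ has norm at most $1/8$. Applying this to the indicator function of a finite set $B\subset\Gamma$ gives

$$
E(B):=\#\{(\gamma,i)\in B\times I:s_i\gamma\in B\}\le\frac d8|B|.\tag{3.1}
$$

Applying it to $1_A-\mu(A)$ gives, for all $a\in\mathcal A$ and $A\in\mathrm{MALG}$,

$$
\frac1d\sum_{i\in I}\mu\{x\in A:s_i^ax\in A\}\le\mu(A)^2+\frac18\mu(A).\tag{3.2}
$$

Fix a finite field $\mathbb F$ with more than $d$ elements, and distinct nonzero points $t_i\in\mathbb F$ for $i\in I$. Let $W$ be the space of polynomials over $\mathbb F$ of degree at most $3d/8$. We need two elementary facts.

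**(P1)** The values of an element of $W$ may be prescribed arbitrarily at $0$ together with any set of at most $3d/8$ of the points $t_i$.

**(P2)** Distinct elements of $W$ differ at no fewer than $5d/8$ of the points $t_i$.

**Definition 3.1.** Let $L$ be the separable metric space of measurable maps $p:X\to W$, written $x\mapsto p_x$, with

$$
\operatorname{dist}(p,p')=\mu\{x:p_x\ne p'_x\}.
$$

The *defect* of $p$ with respect to an action $a$, and the set *decoded* from $p$, are

$$
\operatorname{def}_a(p)=\frac1d\sum_{i\in I}\mu\{x:p_x(t_i)\ne p_{s_i^ax}(t_{\bar\imath})\},
\qquad
\operatorname{dec}(p)=\{x:p_x(0)\ne0\}.
$$

We use the same notation for actions on other probability spaces.

One may picture each point $x$ as holding a secret $p_x(0)$, which it splits into $d$ shares $p_x(t_i)$. It must agree with each neighbor on the share that belongs to their common edge. The defect is the proportion of edges on which this fails.

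For fixed $p$, the function $a\mapsto\operatorname{def}_a(p)$ is continuous. Indeed, it is a finite linear combination of the functions $a\mapsto\mu(s_i^aP\cap P')$, where $P$ and $P'$ are level sets of $p$. We also have

$$
|\operatorname{def}_a(p)-\operatorname{def}_a(p')|\le2\operatorname{dist}(p,p'),
\qquad
\mu(\operatorname{dec}(p)\triangle\operatorname{dec}(p'))\le\operatorname{dist}(p,p').\tag{3.3}
$$

Finally, for any isomorphism $T$ of probability spaces,

$$
\operatorname{def}_{T\cdot a}(p\circ T^{-1})=\operatorname{def}_a(p),
\qquad
\operatorname{dec}(p\circ T^{-1})=T\operatorname{dec}(p).\tag{3.4}
$$

**Lemma 3.2.** *Let $a\in\mathcal A$ and $p,p'\in L$. If $\operatorname{dist}(p,p')\le1/4$, then*

$$
\operatorname{dist}(p,p')\le4\big(\operatorname{def}_a(p)+\operatorname{def}_a(p')\big).
$$

*Proof.* Let $A=\{x:p_x\ne p'_x\}$. By (P2), every $x\in A$ has at least $5d/8$ indices $i$ with $p_x(t_i)\ne p'_x(t_i)$. If such a pair $(x,i)$ contributes to neither defect, then $p_{s_i^ax}(t_{\bar\imath})\ne p'_{s_i^ax}(t_{\bar\imath})$, so $s_i^ax\in A$. Averaging over $i$, integrating over $A$, and using (3.2), we obtain

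$$
\frac58\mu(A)\le\mu(A)^2+\frac18\mu(A)+\operatorname{def}_a(p)+\operatorname{def}_a(p').
$$

Thus $\mu(A)\big(\tfrac12-\mu(A)\big)\le\operatorname{def}_a(p)+\operatorname{def}_a(p')$. If $\mu(A)\le1/4$, the left side is at least $\mu(A)/4$. ∎

### 3.2 Extending Partial Codewords

**Definition 3.3.** Let $B\subset\Gamma$. A function $c:B\to W$ is *consistent* if

$$
c_\gamma(t_i)=c_{s_i\gamma}(t_{\bar\imath})\quad\text{whenever }\gamma\in B\text{ and }s_i\gamma\in B.\tag{3.5}
$$

A finite set $D\subset\Gamma$ is *saturated* if every $\gamma\notin D$ has at most $d/4$ indices $i$ with $s_i\gamma\in D$.

The equation (3.5) for the pair $(\gamma,i)$ is the same as the equation for $(s_i\gamma,\bar\imath)$. The empty set is saturated, and so is every right translate of a saturated set.

**Lemma 3.4.** *Every finite subset of $\Gamma$ is contained in a saturated set.*

*Proof.* Start with a finite set $D_0$. As long as the current set $D$ is not saturated, adjoin an element $\gamma\notin D$ that has more than $d/4$ indices $i$ with $s_i\gamma\in D$. Each such index contributes the two new pairs $(\gamma,i)$ and $(s_i\gamma,\bar\imath)$ to the count in (3.1). After $k$ steps we therefore have

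$$
\frac{kd}2\le E(D)\le\frac d8(|D_0|+k).
$$

Hence the process stops after at most $|D_0|/3$ steps. ∎

**Lemma 3.5.** *Let $D$ be saturated and let $f\in\mathbb F^\Gamma$. Suppose that $c:D\to W$ is consistent and that $c_\gamma(0)=f(\gamma)$ for all $\gamma\in D$. Then $c$ extends to a consistent function on $\Gamma$ with $c_\gamma(0)=f(\gamma)$ for all $\gamma\in\Gamma$.*

*Proof.* By compactness of $W^\Gamma$, it suffices to find such an extension to $D\cup B$ for every finite $B\subset\Gamma\setminus D$. We use induction on $|B|$. There is nothing to prove if $B$ is empty.

Otherwise, by (3.1), some $\gamma\in B$ has at most $d/8$ indices $i$ with $s_i\gamma\in B$. By induction, extend $c$ to $D\cup(B\setminus\{\gamma\})$. Since $D$ is saturated, there are at most $d/4+d/8=3d/8$ indices $i$ with $s_i\gamma\in D\cup B$. By (P1), we can choose $c_\gamma\in W$ so that $c_\gamma(0)=f(\gamma)$ and, for each of these indices,

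$$
c_\gamma(t_i)=\begin{cases}c_{s_i\gamma}(t_{\bar\imath})&\text{if }s_i\ne e,\\0&\text{if }s_i=e.\end{cases}
$$

The set of indices with $s_i=e$ is preserved by $i\mapsto\bar\imath$. Hence all equations (3.5) on $D\cup B$ that involve $\gamma$ hold. ∎

Let $C\subset W^\Gamma$ be the compact abelian group of consistent functions on $\Gamma$. The group $\Gamma$ acts on $C$ by continuous automorphisms through $(g\cdot c)_\gamma=c_{\gamma g}$. It acts on $\mathbb F^\Gamma$ by the same formula. The homomorphism

$$
\sigma:C\to\mathbb F^\Gamma,\qquad\sigma(c)(\gamma)=c_\gamma(0),
$$

is continuous and equivariant. It is surjective by Lemma 3.5 with $D=\varnothing$. Let $C_0=\ker\sigma$.

**Lemma 3.6.** *Every nontrivial continuous character of $C_0$ has finite stabilizer in $\Gamma$.*

*Proof.* Let $\chi$ be such a character. Since $C_0$ is profinite, $\chi$ has open kernel. Thus $\chi(c)$ depends only on $c|_D$ for some finite set $D$. By Lemma 3.4, we may assume that $D$ is saturated.

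Put $D^+=D\cup\bigcup_is_iD$. For all but finitely many $g\in\Gamma$, the sets $D^+$ and $D^+g$ are disjoint. Fix such a $g$. No equation (3.5) relates a point of $D$ to a point of $Dg$. Moreover, $s_i\gamma\in D$ forces $\gamma\in D^+$, while $s_j\gamma\in Dg$ forces $\gamma\in D^+g$. These cannot both occur for one $\gamma$, so $D\cup Dg$ is saturated.

Choose $c\in C_0$ with $\chi(c)\ne1$. The function equal to $c$ on $D$ and to $0$ on $Dg$ is consistent. By Lemma 3.5 with $f=0$, it extends to some $c'\in C_0$. Then $\chi(c')=\chi(c)\ne1$. On the other hand, $g\cdot c'$ vanishes on $D$, so $\chi(g\cdot c')=1$. Hence $g$ does not fix $\chi$. ∎

### 3.3 Every Set Is Encoded in an Extension

**Theorem 3.7.** *Let $a$ be an action of $\Gamma$ on $(X,\mu)$ and let $A\subset X$ be measurable. There are a regular extension $b$ of $a$, with factor map $\pi:Z\to X$, and a measurable map $p:Z\to W$ such that*

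$$
\operatorname{def}_b(p)=0\qquad\text{and}\qquad\operatorname{dec}(p)=\pi^{-1}A.
$$

The extension chooses, over each point of $X$, a uniformly random codeword whose secrets record the visits of the orbit to $A$.

*Proof.* Define an equivariant map $f:X\to\mathbb F^\Gamma$ by $f(x)(\gamma)=1_A(\gamma^ax)$. Let

$$
Z=\{(x,c)\in X\times C:\sigma(c)=f(x)\}.
$$

Let $b$ be the diagonal action, and put $\pi(x,c)=x$ and $p_{(x,c)}=c_e$. The value of $p$ at $s_i^b(x,c)$ is $c_{s_i}$. Since $c$ is consistent, the equations in the definition of the defect hold at every point of $Z$. Also $c_e(0)=1_A(x)$, so $\operatorname{dec}(p)=\pi^{-1}A$.

We now define the measure. Choose a Borel section $\tau:\mathbb F^\Gamma\to C$ of $\sigma$ [Kec95, Thm. 12.17]. Identify $X\times C_0$ with $Z$ through $(x,k)\mapsto(x,\tau(f(x))+k)$. In these coordinates,

$$
g^b(x,k)=\big(g^ax,\ g\cdot k+\beta(g,x)\big),
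\qquad
\beta(g,x)=g\cdot\tau(f(x))-\tau(f(g^ax))\in C_0.
$$

Automorphisms and translations of $C_0$ preserve its Haar probability measure. Thus $b$ preserves the product of $\mu$ with this measure.

It remains to prove regularity. We have an orthogonal decomposition

$$
L^2(Z)\ominus L^2(X)=\bigoplus_{\chi\ne1}L^2(X)\otimes\chi
$$

over the nontrivial characters of $C_0$. By the formula for $g^b$, the group $\Gamma$ permutes these summands as it permutes the characters. The sum over one orbit of characters is therefore a representation induced from a stabilizer $\Lambda$, which is finite by Lemma 3.6. Every representation of $\Lambda$ is contained in a multiple of its regular representation, and the regular representation of $\Lambda$ induces $\lambda$. Hence the extension is regular. ∎

## 4 A Complete Invariant for Generic Actions

We first identify the comeager set on which the classification takes place. We then define the invariant, prove that it is complete, and derive the consequences for turbulence and centralizers.

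### 4.1 Encoded Actions Are Generic

**Definition 4.1.** An action $a\in\mathcal A$ is *encoded* if, for every $\varepsilon>0$, the set

$$
\{\operatorname{dec}(p):p\in L,\ \operatorname{def}_a(p)<\varepsilon\}
$$

is dense in $\mathrm{MALG}$. Let $\mathcal C\subset\mathcal A$ be the set of encoded actions.

**Theorem 4.2.** *The set $\mathcal C$ is a conjugation invariant dense $G_\delta$ subset of $\mathcal A$. Every action in $\mathcal A$ is a factor of an action in $\mathcal C$.*

*Proof.* Invariance follows from (3.4). For $A\in\mathrm{MALG}$ and $\varepsilon>0$, let $U(A,\varepsilon)$ be the set of $a\in\mathcal A$ for which some $p\in L$ satisfies

$$
\operatorname{def}_a(p)<\varepsilon\qquad\text{and}\qquad\mu(\operatorname{dec}(p)\triangle A)<\varepsilon.
$$

This set is open in $\mathcal A$, because the defect of a fixed $p$ is continuous in $a$.

To see that it is dense, let $a\in\mathcal A$ and let $U$ be a neighborhood of $a$. Take $b$, $\pi$, and $p$ from Theorem 3.7, and then take $T$ from Lemma 2.1. The action $TbT^{-1}$ belongs to $U$, and it belongs to $\mathcal A$ by (A2). By (3.4), the map $p\circ T^{-1}$ has zero defect for this action and decodes to $A$. Hence $TbT^{-1}\in U(A,\varepsilon)$.

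If $(A_k)$ is a dense sequence in $\mathrm{MALG}$, then $\mathcal C=\bigcap_{k,n}U(A_k,1/n)$. The Baire category theorem gives the first assertion.

For the second, start from $a\in\mathcal A$ and apply Theorem 3.7 repeatedly to obtain a tower of regular extensions

$$
X=Z_0\leftarrow Z_1\leftarrow Z_2\leftarrow\cdots.
$$

When $Z_n$ is constructed, fix a countable dense subset of its measure algebra. Arrange the construction so that the pullback of each of these sets is treated at some later stage. The inverse limit $Z_\infty$ is a regular extension of $X$, since

$$
L^2(Z_\infty)\ominus L^2(X)=\bigoplus_n\big(L^2(Z_{n+1})\ominus L^2(Z_n)\big).
$$

Maps of zero defect pull back to maps of zero defect, and the treated sets are dense in the measure algebra of $Z_\infty$. An isomorphic copy of the limit action on $X$ therefore belongs to $\mathcal C$. ∎

### 4.2 Definition of the Invariant

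For $a\in\mathcal A$ and $n\ge6$, put

$$
L_n(a)=\{p\in L:\operatorname{def}_a(p)<2^{-n}\}.
$$

This set is open in $L$ by (3.3). It is nonempty, since it contains the zero map.

**Proposition 4.3.** *The relation $\operatorname{dist}(p,p')<1/4$ is an equivalence relation on $L_n(a)$. It has countably many classes. Each class is open in $L$ and has diameter at most $2^{3-n}$.*

*Proof.* By Lemma 3.2, related points have distance less than $2^{3-n}\le1/8$. This gives the diameter bound, and transitivity follows from the triangle inequality. Each class is the intersection of $L_n(a)$ with an open ball. Since $L$ is separable, there are only countably many classes. ∎

We call these classes the *sectors of level $n$* of $a$.

**Definition 4.4.** For $a\in\mathcal A$, let $M(a)$ be the countably infinite set of pairs $u=(n,\Sigma)$, where $n\ge6$ and $\Sigma$ is a sector of level $n$. Given $u=(n,\Sigma)$, $u'=(n',\Sigma')$, and $\gamma\in\Gamma$, define

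$$
\ell(u)=n,\qquad
m(u)=\inf_{p\in\Sigma}\mu(\operatorname{dec}(p)),\qquad
\delta_\gamma(u,u')=\inf_{p\in\Sigma,\ p'\in\Sigma'}\mu\big(\gamma^a\operatorname{dec}(p)\triangle\operatorname{dec}(p')\big).
$$

We regard $M(a)$ as a structure in the countable language $\mathcal L$ with the relations

$$
\ell(u)=n,\qquad m(u)<q,\qquad\delta_\gamma(u,u')<q\qquad(n\ge6,\ q\in\mathbb Q,\ \gamma\in\Gamma).
$$

An isomorphism between two such structures is precisely a bijection that preserves $\ell$, $m$, and all the functions $\delta_\gamma$.

**Theorem 4.5.** *Two actions $a,b\in\mathcal C$ are conjugate if and only if $M(a)\cong M(b)$. The structures can be given the universe $\mathbb N$ in such a way that $M:\mathcal A\to\operatorname{Mod}(\mathcal L)$ is Borel.*

The idea is that a sector of high level determines a measurable set up to a small error. For an encoded action, the measure algebra can then be recovered as a completion of $M(a)$.

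*Proof.* If $b=T\cdot a$, then by (3.4) the isometry $p\mapsto p\circ T^{-1}$ of $L$ induces an isomorphism $M(a)\to M(b)$.

For the converse, we first make some observations about a single encoded action $a$. Let $u=(n,\Sigma)$ and $u'=(n',\Sigma')$ belong to $M(a)$. For any $p\in\Sigma$ and $p'\in\Sigma'$, Proposition 4.3 and (3.3) give

$$
\begin{aligned}
|m(u)-\mu(\operatorname{dec}(p))|&\le2^{3-n},\\
\big|\delta_\gamma(u,u')-\mu\big(\gamma^a\operatorname{dec}(p)\triangle\operatorname{dec}(p')\big)\big|&\le2^{3-n}+2^{3-n'}.
\end{aligned}\tag{4.1}
$$

Say that a sequence $u_j=(n_j,\Sigma_j)$ *represents* $A\in\mathrm{MALG}$ if $n_j\to\infty$ and $\operatorname{dec}(p_j)\to A$ for some choice of $p_j\in\Sigma_j$. By the diameter bound, the choice does not matter. The following statements hold.

1. Every $A\in\mathrm{MALG}$ is represented by some sequence. This is because $a$ is encoded.
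2. A sequence $(u_j)$ represents some set if and only if $\ell(u_j)\to\infty$ and $\delta_e(u_j,u_k)\to0$ as $j,k\to\infty$. This follows from (4.1) and the completeness of $\mathrm{MALG}$.
3. If $(u_j)$ represents $A$ and $(u'_j)$ represents $B$, then $m(u_j)\to\mu(A)$ and $\delta_\gamma(u_j,u'_j)\to\mu(\gamma^aA\triangle B)$. This also follows from (4.1).

Now let $a,b\in\mathcal C$ and let $\Phi:M(a)\to M(b)$ be an isomorphism. Given $A$, choose a sequence $(u_j)$ that represents it. By statement 2, the sequence $(\Phi(u_j))$ represents a set, which we call $\theta(A)$. By statement 3 with $\gamma=e$, this set does not depend on the chosen sequence. The same construction for $\Phi^{-1}$ gives an inverse, so $\theta$ is a bijection of $\mathrm{MALG}$. Statement 3 yields

$$
\mu(\theta(A))=\mu(A),
\qquad
\mu\big(\gamma^b\theta(A)\triangle\theta(B)\big)=\mu(\gamma^aA\triangle B).\tag{4.2}
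$$

We have $A\subset B$ if and only if $\mu(A\triangle B)=\mu(B)-\mu(A)$. Hence (4.2) with $\gamma=e$ shows that $\theta$ is an order isomorphism. It is therefore a measure preserving automorphism of the measure algebra, and is induced by some $T\in\operatorname{Aut}(X,\mu)$. Taking $B=\gamma^aA$ in (4.2) gives $\gamma^bTA=T\gamma^aA$ for all $A$ and $\gamma$. Thus $b=T\cdot a$.

It remains to check that $M$ is Borel. Fix a dense sequence $(p^k)$ in $L$. Call a pair $(n,k)$ with $n\ge6$ *active* for $a$ if $p^k\in L_n(a)$ and no $j<k$ satisfies both $p^j\in L_n(a)$ and $\operatorname{dist}(p^j,p^k)<1/4$. This is a Borel condition on $a$. Since sectors are open, the active pairs correspond bijectively to the elements of $M(a)$.

For the same reason, the infima in Definition 4.4 may be taken over the terms of the dense sequence that lie in the given sectors. They are consequently Borel functions of $a$. Listing the active pairs in the order of a fixed enumeration of $\mathbb N^2$ gives the required Borel map. ∎

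### 4.3 The Failure of Turbulence

**Corollary 4.6.** *Conjugation on $\mathcal A$ is not generically turbulent.*

*Proof.* Suppose that it is. The Borel map $M$ sends conjugate actions to isomorphic structures. By Theorem 2.2(b), it sends a comeager set $\mathcal D\subset\mathcal A$ into one isomorphism class. By Theorems 4.2 and 4.5, the comeager set $\mathcal C\cap\mathcal D$ lies in one conjugacy class. This contradicts the meagerness of orbits in Theorem 2.2(a). ∎

**Corollary 4.7.** *Let $\Gamma$ be any countably infinite group. Conjugation on $\mathrm{ERG}(\Gamma)$ is generically turbulent if and only if $\Gamma$ does not have property (T) and no conjugacy class is comeager in $\mathrm{ERG}(\Gamma)$.*

*Proof.* Property (T) excludes generic turbulence by Proposition 2.5 and Corollary 4.6. A comeager class excludes it by Theorem 2.2(a).

The converse combines known results. Suppose that $\Gamma$ does not have property (T) and that no class is comeager in $\mathrm{ERG}(\Gamma)$. Then $\mathrm{ERG}(\Gamma)$ is a dense $G_\delta$ subset of $A(\Gamma)$ [KP08], so no class is comeager in $A(\Gamma)$. The space $A(\Gamma)$ contains a turbulent point with dense orbit [KLP10, §6]. By the topological zero-one law [Kec95, Thm. 8.46], every class is meager. Theorem 2.2(a) now gives an invariant dense $G_\delta$ subset of $A(\Gamma)$ on which conjugation is turbulent. Its intersection with $\mathrm{ERG}(\Gamma)$ has the same property, because passing to an invariant dense $G_\delta$ subset preserves density, somewhere density, and meagerness of the sets involved. ∎

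The sectors also show directly what happens to local orbits. Near an encoded action, small conjugations cannot accumulate to a large one.

**Proposition 4.8.** *Let $a\in\mathcal C$ and let $V_0$ be a neighborhood of the identity in $\operatorname{Aut}(X,\mu)$. There are an open neighborhood $U\subset\mathcal A$ of $a$ and a symmetric open neighborhood $V$ of the identity with the following property. If $T_1,\dots,T_h\in V$ and $(T_k\cdots T_1)\cdot a\in U$ for every $k\le h$, then $T_h\cdots T_1\in V_0$. In particular, $\mathcal O(a,U,V)\subset V_0\cdot a$.*

*Proof.* We may assume that $V_0=\{T:\mu(TA_j\triangle A_j)<3\varepsilon\text{ for all }j\}$ for finitely many sets $A_j$. Choose $n\ge6$ with $2^{3-n}<\varepsilon$. Choose $p^j\in L_n(a)$ with $\mu(\operatorname{dec}(p^j)\triangle A_j)<\varepsilon$, and put

$$
\begin{aligned}
U&=\{b\in\mathcal A:\operatorname{def}_b(p^j)<2^{-n}\text{ for all }j\},\\
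V&=\{T:\operatorname{dist}(p^j\circ T,p^j)<1/4\text{ for all }j\}.
\end{aligned}
$$

Given $T_1,\dots,T_h$ as in the statement, write $R_k=T_k\cdots T_1$ and $R_0=\mathrm{id}$. By (3.4), we have $p^j\circ R_k\in L_n(a)$ for all $k$. Moreover,

$$
\operatorname{dist}(p^j\circ R_k,\ p^j\circ R_{k-1})=\operatorname{dist}(p^j\circ T_k,\ p^j)<1/4.
$$

Thus $p^j\circ R_h$ lies in the same sector as $p^j$, and their distance is less than $\varepsilon$. By (3.3) and (3.4), it follows that $\mu(R_h^{-1}A_j\triangle A_j)<3\varepsilon$. Hence $R_h\in V_0$. ∎

**Corollary 4.9.** *The centralizer in $\operatorname{Aut}(X,\mu)$ of any $a\in\mathcal C$ has a neighborhood basis at the identity consisting of open subgroups. In particular, it is totally disconnected.*

*Proof.* Given $V_0$, take $U$ and $V$ from Proposition 4.8. The elements of $V$ that commute with $a$ generate an open subgroup of the centralizer. All their products fix $a$, so this subgroup is contained in $V_0$. ∎

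## 5 An Example of a Kazhdan Group with No Comeager Conjugacy Class

We now construct a Kazhdan group whose ergodic actions can be approximated by actions of many mutually independent quotients. This will force every conjugacy class to be meager. We start from the following theorem of Gromov and Olshanskii.

**Theorem 5.1** (see [Oza04, Thm. 1]). *There is a countable group $G$ with property (T) that has uncountably many pairwise nonisomorphic infinite simple quotients.*

Fix such a group $G$. The normal subgroups $N$ for which $G/N$ is infinite and simple form a Borel subset of $\{0,1\}^G$, since the defining conditions involve only countable quantifiers. This set is uncountable, so it contains a Cantor set $Y$.

Let $\mathcal K(Y)$ be the compact space of nonempty closed subsets of $Y$, with the Vietoris topology. For $K\in\mathcal K(Y)$, put

$$
N_K=\bigcap_{N\in K}N.
$$

For each $g\in G$, the set $\{K:g\in N_K\}$ is clopen, because $\{N\in Y:g\in N\}$ is clopen. Our example will be $G/N_K$ for a generic $K$.

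**Lemma 5.2.** *If $J$ and $J'$ are disjoint nonempty finite subsets of $Y$, then $N_JN_{J'}=G$.*

*Proof.* Let $N\in Y$. If two normal subgroups of $G$ map onto $G/N$, then so does their intersection. Indeed, the intersection contains their commutator subgroup, and $G/N$ is perfect. Every member of $Y$ other than $N$ maps onto $G/N$, since distinct maximal normal subgroups generate $G$.

Thus, for each $N\in J\cup J'$, the intersection of the remaining members of $J\cup J'$ maps onto $G/N$. It follows that $G\to\prod_{N\in J\cup J'}G/N$ is surjective. Given $g\in G$, choose $h\in G$ that is trivial in the coordinates from $J$ and agrees with $g$ in the coordinates from $J'$. Then $h\in N_J$ and $h^{-1}g\in N_{J'}$. ∎

Let $G$ act on the compact space $\Omega=(\{0,1\}^{\mathbb N})^G$ by $(g\cdot\omega)(\gamma)=\omega(\gamma g)$. Let $\mathcal E$ be the set of ergodic invariant probability measures on $\Omega$, with the weak\* topology.

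The space $\mathcal E$ is compact, as observed by Glasner and Weiss [GW97]. To see this, let $S\subset G$ and $r<1$ be obtained from property (T) and (2.2). An invariant measure $\nu$ is ergodic if and only if

$$
\Big\|\frac1{|S|}\sum_{s\in S}\varphi\circ s-\nu(\varphi)\Big\|_{L^2(\nu)}\le r\,\|\varphi-\nu(\varphi)\|_{L^2(\nu)}
\quad\text{for all }\varphi\in C(\Omega),
$$

and this is a closed condition on $\nu$.

For $K\in\mathcal K(Y)$, let $\mathcal E_K\subset\mathcal E$ consist of the measures concentrated on the fixed points of $N_K$. The next proof is an instance of Fort's principle that a semicontinuous set-valued map is continuous at a generic point [For51].

**Lemma 5.3.** *There is a set $K\in\mathcal K(Y)$ with the following property. For every open set $O\subset\mathcal E$ that meets $\mathcal E_K$, there is an uncountable family of pairwise disjoint nonempty finite sets $J\subset K$ such that $O$ meets $\mathcal E_J$.*

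*Proof.* We first check that $\{(K,\nu):\nu\in\mathcal E_K\}$ is closed. Suppose that $K_n\to K$, $\nu_n\to\nu$, and $\nu_n\in\mathcal E_{K_n}$. If $g\in N_K$, then $g\in N_{K_n}$ for large $n$. The fixed point set of $g$ is closed and has full measure for these $\nu_n$, so it has full measure for $\nu$.

Fix a countable base of $\mathcal E$. For each basic open set $B$, compactness now shows that

$$
\mathcal H_B=\{K\in\mathcal K(Y):\mathcal E_K\cap\overline B\ne\varnothing\}
$$

is closed. Its boundary is therefore nowhere dense. The perfect sets are comeager in $\mathcal K(Y)$ [Kec95, 8.8], so we may choose a perfect $K$ that lies on none of these boundaries.

Let $O$ be an open set that meets $\mathcal E_K$. Choose a basic open set $B$ that meets $\mathcal E_K$ and satisfies $\overline B\subset O$. Then $K\in\mathcal H_B$, so $K$ is an interior point of $\mathcal H_B$. Hence there is a partition of $K$ into nonempty relatively clopen sets $K_1,\dots,K_h$ such that every set consisting of one point from each $K_j$ belongs to $\mathcal H_B$. Each $K_j$ has the cardinality of the continuum, since $K$ is perfect. We can therefore choose uncountably many such sets that are pairwise disjoint. ∎

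**Theorem 5.4.** *Let $K$ be as in Lemma 5.3 and let $\Gamma=G/N_K$. Then $\Gamma$ is an infinite group with property (T), and every conjugacy class is meager in $\mathrm{ERG}(\Gamma)$. No invariant comeager subset of $\mathrm{ERG}(\Gamma)$ has a Borel complete invariant with values in $\mathbb R$.*

We obtain meagerness from a form of disjointness, as Foreman and Weiss do in the amenable case [FW04]. The use of separability against uncountably many simple quotients is similar to the argument of [Oza04].

*Proof.* The group $\Gamma$ is a quotient of $G$ and has an infinite quotient. It is therefore infinite and has property (T). We regard its actions as actions of $G$.

Fix $a\in\mathrm{ERG}(\Gamma)$. Let $\mathcal D$ be the set of $b\in\mathrm{ERG}(\Gamma)$ for which some subgroup of $G$ acts trivially under $b$ and ergodically under $a$.

*Step 1: $\mathcal D$ is dense.* Let $b_0\in\mathrm{ERG}(\Gamma)$. Consider a neighborhood of $b_0$ of the form (2.1), given by sets $A_j$, a finite set $Q\subset G$ containing $e$, and $\varepsilon>0$. Put $A_{j,\gamma}=\gamma^{b_0}A_j$ for $\gamma\in Q$.

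Let $h:X\to\{0,1\}^{\mathbb N}$ list the indicator functions of these finitely many sets, followed by zeros. Let $A^*_{j,\gamma}\subset\Omega$ be the clopen set on which the corresponding entry of $\omega(e)$ equals $1$. The map $x\mapsto(h(g^{b_0}x))_{g\in G}$ is equivariant and pulls $A^*_{j,\gamma}$ back to $A_{j,\gamma}$. It pushes $\mu$ forward to a measure $\nu_0\in\mathcal E_K$.

Let $O$ be the open set of all $\nu\in\mathcal E$ with the following two properties.

1. We have $\nu(\gamma A^*_{j,e}\triangle A^*_{j,\gamma})<\varepsilon/3$ for all $j$ and all $\gamma\in Q$.
2. The joint distribution of the sets $A^*_{j,\gamma}$ under $\nu$ is at $\ell^1$ distance less than $\varepsilon/3$ from that of the sets $A_{j,\gamma}$ under $\mu$.

Then $\nu_0\in O$. Lemma 5.3 gives uncountably many pairwise disjoint finite sets $J\subset K$ for which $O$ meets $\mathcal E_J$.

For each of these sets, let $H_J\subset L^2_0(X)$ be the space of vectors fixed by $\kappa^a(N_J)$. Since $N_J$ is normal, the projection onto $H_J$ commutes with $\kappa^a(G)$. If $J'$ is another set in the family, this projection maps $H_{J'}$ into $H_J\cap H_{J'}$. The intersection is zero, by Lemma 5.2 and the ergodicity of $a$. Hence the spaces $H_J$ are pairwise orthogonal. By separability, $H_J=0$ for some $J$. For this $J$, the group $N_J$ acts ergodically under $a$.

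Choose $\nu\in O\cap\mathcal E_J$. Let $Z$ be the product of $(\Omega,\nu)$ with a nontrivial Bernoulli shift of the infinite group $G/N_J$. The diagonal action on $Z$ is ergodic, since Bernoulli shifts are weakly mixing. The space $Z$ is nonatomic, and $N_J\supset N_K$ acts trivially on it.

View the sets $A^*_{j,\gamma}$ as subsets of $Z$. By property 2, we can match the atoms of the two finite partitions outside a set of measure less than $\varepsilon/3$. This gives an isomorphism $T:Z\to X$ with $\mu(TA^*_{j,\gamma}\triangle A_{j,\gamma})<\varepsilon/3$ for all $j$ and $\gamma\in Q$. Let $b$ be the action transported to $X$ by $T$. Then $b\in\mathcal D$, and property 1 gives

$$
\mu(\gamma^bA_j\triangle\gamma^{b_0}A_j)
\le\mu(A_j\triangle TA^*_{j,e})+\nu(\gamma A^*_{j,e}\triangle A^*_{j,\gamma})+\mu(TA^*_{j,\gamma}\triangle A_{j,\gamma})<\varepsilon.
$$

This proves that $\mathcal D$ is dense.

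*Step 2: the conjugacy class of $a$ is meager.* Fix a unit vector $\xi\in L^2_0(X)$ and a dense sequence $(\zeta_j)$ in $L^2_0(X)$. Let $U_n$ be the open set of $b\in\mathrm{ERG}(\Gamma)$ for which some finitely supported probability measure $\eta$ on $G$ satisfies

$$
\|\kappa^b(\eta)\xi-\xi\|<\frac1n
\qquad\text{and}\qquad
\|\kappa^a(\eta)\zeta_j\|<\frac1n\quad\text{for }j\le n.\tag{5.1}
$$

We claim that $\mathcal D\subset U_n$. Let $b\in\mathcal D$, and let $N$ act trivially under $b$ and ergodically under $a$. Consider the closed convex hull of the $\kappa^a(N)$-orbit of $(\zeta_1,\dots,\zeta_n)$ in $L^2_0(X)^n$. Its unique element of least norm is $N$-invariant, and is therefore zero. Some $\eta$ supported on $N$ thus satisfies the second condition in (5.1). It satisfies the first because $\kappa^b(\eta)$ is the identity. This proves the claim, so $\bigcap_nU_n$ is comeager.

Let $b\in\bigcap_nU_n$, with witnesses $\eta_n$. Then $\kappa^a(\eta_n)\to0$ strongly, while $\kappa^b(\eta_n)\xi\to\xi$. Hence $\kappa^a$ and $\kappa^b$ are not unitarily equivalent, and $b$ is not conjugate to $a$.

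*Step 3: there is no real-valued complete invariant.* The space $\mathrm{ERG}(\Gamma)$ has a dense conjugacy class [Kec10, Thm. 13.1]. By the topological zero-one law, a conjugation invariant Borel function from an invariant comeager set to $\mathbb R$ is constant on a comeager set. Since every conjugacy class is meager, such a function is not a complete invariant. ∎
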